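\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{result}[theorem]{Result}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Fekete--Szeg\H{o} below capacity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Algebraic numbers of large degree whose conjugates all lie near a compact set of capacity less than one cannot be integers. We determine how fast their leading coefficients must grow, allowing also $p$-adic splitting conditions: the least rate is the reciprocal of the integer Chebyshev constant. For $[0,1]$ this proves a conjecture of Chudnovsky and Montgomery. We then show that the Bombieri--Zannier lower bound for the heights of totally $p$-adic numbers is sharp up to an absolute additive constant, for every finite set of primes. The known upper bound was twice as large. Both results rest on a description of the possible limiting distributions of the conjugates.
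\end{abstract}

\maketitle

\section{Introduction}

Fix a compact set $\Sigma\subset\C$ that is stable under complex conjugation, and write $c(\Sigma)$ for its logarithmic capacity. For an algebraic number $\alpha$, let $P_\alpha\in\Z[z]$ be its primitive minimal polynomial, with leading coefficient $b_\alpha>0$. By the theorems of Fekete \cite{Fek} and Fekete--Szeg\H{o} \cite{FS}, we have $c(\Sigma)\geq1$ exactly when each neighborhood of $\Sigma$ contains all the zeros of infinitely many $P_\alpha$ with $b_\alpha=1$. Below capacity one the leading coefficients have to grow. Schur \cite{Schur} observed this for $[-1,1]$, and the general statement is as follows.

\begin{result}[Levenberg--Londhe, {\cite[Corollary~4.6]{LL}}]\label{R:LL}
Suppose that $0<c(\Sigma)<1$ and $\deg\alpha_n\to\infty$, and that each neighborhood of $\Sigma$ contains all conjugates of $\alpha_n$ for large $n$. Then
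\[
\liminf_{n\to\infty} b_{\alpha_n}^{1/\deg\alpha_n}\geq c(\Sigma)^{-1/2}.
\]
\end{result}

Levenberg and Londhe deduce this from the asymptotic lower bound $\frac12\log(1/c(\Sigma))$ for the height attached to $\Sigma$. They construct numbers whose heights tend to $\log(1/c(\Sigma))$, and they ask whether either value can be improved. Two older problems concern the same gap.

The first involves the \emph{integer Chebyshev constant}
\begin{equation}\label{E:t}
t(\Sigma)=\inf\big\{\|Q\|_\Sigma^{1/N} : N\geq1,\ 0\neq Q\in\Z[z],\ \deg Q\leq N\big\},
\end{equation}
where $\|Q\|_\Sigma=\max_\Sigma|Q|$. It satisfies $c(\Sigma)\leq t(\Sigma)\leq c(\Sigma)^{1/2}$ when $c(\Sigma)\leq 1$. Taking resultants shows that Result~\ref{R:LL} remains true with $1/t(\Sigma)$ on the right. Chudnovsky \cite{Chu} and Montgomery \cite[Chapter~10]{Mon} conjectured that for $[0,1]$ this bound is attained by irreducible polynomials with all zeros in $[0,1]$; see the account in \cite[Section~1]{Pri}.

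The second problem is $p$-adic. Let $S$ be a finite set of primes. For $p\in S$, fix a finite Galois extension $K_p/\Q_p$ with ring of integers $O_p$, ramification index $e_p$, and residue field of order $q_p$. Let $L_S$ be the field of all $\alpha$ such that $P_\alpha$ splits in $K_p$ for every $p\in S$. Put
\[
\beta=\frac12\sum_{p\in S}\frac{\log p}{e_p(q_p+1)},\qquad
\Gamma=\sum_{p\in S}\frac{\log p}{e_p(q_p-1)},
\]
and note that
\begin{equation}\label{E:betaGamma}
0\leq \frac{\Gamma}{2}-\beta\leq\sum_p\frac{\log p}{p^2-1}<0.57 .
\end{equation}
We write $h$ for the absolute logarithmic Weil height.

\begin{result}[Bombieri--Zannier \cite{BZ}, Fili \cite{Fili}]\label{R:BZ}
We have
\[
\beta\leq\liminf_{\alpha\in L_S}h(\alpha)\leq\Gamma .
\]
\end{result}

\noindent Here $\exp(-\Gamma)$ is the capacity of $\prod_{p\in S}O_p$, so the two bounds are again essentially $\frac12\log(1/c)$ and $\log(1/c)$. Fili and Petsche \cite{FP} raised the lower bound by a bounded amount. To our knowledge the factor $2$ has not been reduced since \cite{BZ}.

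We treat the two problems together. Let $V=S\cup\{\infty\}$, where $S$ may be empty, and let $K_\infty$ be $\R$ or $\C$. Let $G_v$ be the Galois group of $K_v/\Q_v$, let $d_v$ be its order, and let $d$ be the least common multiple of the $d_v$. The usual absolute value of $\Q_v$ extends to an absolute value $|\cdot|_v$ on $\overline\Q_v$.

An \emph{adelic set} is a family $\Sigma=(\Sigma_v)_{v\in V}$ of nonempty compact $G_v$-stable sets $\Sigma_v\subset K_v$, with $\Sigma_p\subset O_p$ for $p\in S$. We define $t(\Sigma)$ by \eqref{E:t}, with
\[
\|Q\|_\Sigma=\prod_{v\in V}\max_{\Sigma_v}|Q|_v .
\]
Thus $t(\Sigma)\leq1$. A sequence $\{\alpha_n\}$ \emph{approaches} $\Sigma$ if $\deg\alpha_n\to\infty$ and, for each $v\in V$, each neighborhood of $\Sigma_v$ in $K_v$ contains all zeros of $P_{\alpha_n}$ in $\overline\Q_v$ for large $n$. In particular, $P_{\alpha_n}$ must split in $K_v$.

\begin{theorem}\label{T:leading}
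Let $\Sigma$ be an adelic set with $t(\Sigma)>0$. Every sequence $\{\alpha_n\}$ approaching $\Sigma$ satisfies
\[
\liminf_{n\to\infty} b_{\alpha_n}^{1/\deg\alpha_n}\geq\frac1{t(\Sigma)} .
\]
There is a sequence approaching $\Sigma$, with $\deg\alpha_n=dn$ for all large $n$, for which $b_{\alpha_n}^{1/\deg\alpha_n}\to1/t(\Sigma)$.
\end{theorem}

The case $J=[0,1]$ of the next statement is the conjecture of Chudnovsky and Montgomery.

\begin{corollary}\label{C:interval}
Let $J\subset\R$ be a compact interval of positive length. Let $b_n(J)$ be the least value of $b_\alpha$ among the $\alpha$ of degree $n$ with all conjugates in $J$. Then
\[
\lim_{n\to\infty}b_n(J)^{1/n}=\frac1{t(J)} .
\]
\end{corollary}

Our second theorem removes the factor $2$ from Result~\ref{R:BZ}.

\begin{theorem}\label{T:padic}
For every finite set $S$ of primes and every choice of the fields $K_p$,
\[
\beta\leq\liminf_{\alpha\in L_S}h(\alpha)\leq\beta+13 .
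\]
More precisely, $L_S$ contains infinitely many totally real algebraic integers of height less than $\beta+13$.
\end{theorem}

\noindent For example, for the numbers that are totally $p$-adic for all $p\leq X$, the limit inferior of the height is $\frac12\log X+O(1)$. The previous upper bound was $\log X+O(1)$.

Both theorems come from a description of the limiting distributions. Let $\mu_{\alpha,v}$ be the uniform probability measure on the zeros of $P_\alpha$ in $\overline\Q_v$. An \emph{adelic measure} is a family $\mu=(\mu_v)_{v\in V}$ of $G_v$-invariant probability measures on the $K_v$ whose supports form an adelic set, denoted by $\supp\mu$.

\begin{theorem}\label{T:measures}
Let $\mu$ be an adelic measure and let $\lambda\geq0$. The following are equivalent.
\begin{enumerate}
\item[(i)] For every nonzero $Q\in\Z[z]$,
\begin{equation}\label{E:arith}
\sum_{v\in V}\int\log|Q|_v\,d\mu_v\geq-\lambda\deg Q .
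\end{equation}
\item[(ii)] There is a sequence $\{\alpha_n\}$ approaching $\supp\mu$ such that $\mu_{\alpha_n,v}\to\mu_v$ weakly for all $v\in V$, and $(\log b_{\alpha_n})/\deg\alpha_n\to\lambda$.
\end{enumerate}
If these hold, the sequence can be chosen with $\deg\alpha_n=dn$ for all large $n$.
\end{theorem}

\noindent For $S=\emptyset$, this gives a converse to \cite[Theorem~1.4]{LL} for sequences with bounded conjugates.

Here is the plan of the proofs. For Theorem~\ref{T:measures}, we choose at each place a polynomial with well separated zeros distributed like $\mu_v$, and we approximate all these polynomials at once by one with integer coefficients. The approximation can fail only if some integral linear form on polynomials has very small norm. We rule this out by factoring a Hankel determinant of the form and averaging over random points. Theorem~\ref{T:leading} then follows by a minimax argument.

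For Theorem~\ref{T:padic} we have to bound a Chebyshev constant from below. We split an arbitrary polynomial into squarefree layers according to the multiplicities of its factors. At primes smaller than the degree of a layer we use its discriminant, which produces the factor $\frac12$. At much larger primes we avoid the zeros of the layer altogether.

\medskip
\noindent{\bf Remarks on earlier work:}
For $S=\emptyset$ and $\lambda=0$, Theorem~\ref{T:measures} is known in a stronger form, which produces algebraic integers. This is due to Smith \cite{Smith} for real sets and to Orloski and Sardari \cite{OS} for complex sets; Qu and Yang \cite{QY} treat integral points on curves. Rumely \cite{Rum} proved the Fekete--Szeg\H{o} theorem with splitting conditions for adelic sets of capacity greater than one.

When the conjugates are not confined to prescribed subsets of the $K_v$, the duality between small points and small polynomials is known from Balla\"y \cite{Bal} and from Burgos Gil, Menares, Qu and Sombra \cite{BMQS}; see also Szachniewicz \cite{Sza}. The plan of rounding a well chosen polynomial by the geometry of numbers is Smith's, and the minimax step is the linear programming duality of \cite{Smith} and \cite{BMQS}. Proposition~\ref{P:approx} is close in content to Zhang's arithmetic ampleness theorem \cite{Zhang}. Our proof of it uses Hankel determinants in the tradition of Kronecker and P\'olya, and it treats the real, complex and $p$-adic places alike.

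\medskip
Section~\ref{S:prelim} collects the local estimates. Theorems~\ref{T:measures}, \ref{T:leading} and~\ref{T:padic} are proved in Sections~\ref{S:measures}, \ref{S:leading} and~\ref{S:padic}, and Section~\ref{S:further} lists what remains open.

\section{Preliminaries}\label{S:prelim}

\subsection{Potential theory}
In this subsection we fix $v\in V$ and write $|\cdot|=|\cdot|_v$. We call a probability measure $\mu$ on $K_v$ \emph{tame} if it is $G_v$-invariant and has compact support and bounded density with respect to Haar measure. Then $\mu(A)\leq C\diam A$ for all Borel sets $A$. Put
\[
U_\mu(z)=-\int\log|z-y|\,d\mu(y),\qquad I(\mu)=\int U_\mu\,d\mu .
\]
With $k_\eta(z,y)=\log\max(|z-y|,\eta)$, we have
\begin{equation}\label{E:trunc}
0\leq U_\mu(z)+\int k_\eta(z,y)\,d\mu(y)
=\int_0^\eta\mu(\{y:|z-y|<\rho\})\,\frac{d\rho}{\rho}\leq 2C\eta .
\end{equation}
Hence $U_\mu$ is continuous on $K_v$ and $I(\mu)$ is finite.

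For a ring $R$, let $R[z]_{<n}$ denote the polynomials of degree less than $n$. On $K_v[z]_{<n}$ we use the norm
\[
\|f\|_v=\max_{z\in\supp\mu}|f(z)|\exp(nU_\mu(z)),
\]
which depends on $\mu$ and $n$. It is $G_v$-invariant, and
\begin{equation}\label{E:intnorm}
\int\log|f|\,d\mu\leq\log\|f\|_v-nI(\mu).
\end{equation}
For a linear form $\phi$ on $\Q_v[z]_{<n}$, let $\|\phi\|_v$ be the operator norm of its extension to $K_v[z]_{<n}$. This exceeds the operator norm on $\Q_v[z]_{<n}$ by at most a factor depending only on $K_v$. Indeed, if $(\theta_i)$ and $(\theta_i^*)$ are dual bases of $K_v/\Q_v$ for the trace form, then $f=\sum\theta_if_i$ with $f_i=\sum_{\sigma\in G_v}\sigma(\theta_i^*f)\in\Q_v[z]$.

\begin{lemma}\label{L:smooth}
Let $\mu$ be a $G_v$-invariant probability measure on $K_v$ with compact support and without atoms. For $\eta\in|K_v^\times|$, let $\omega_\eta$ be normalized Haar measure on $\{u\in K_v:|u|\leq\eta\}$. Then $\mu*\omega_\eta$ is tame. Given $\eps>0$, for all small $\eta$ and all nonzero $Q\in\Q_v[z]$ we have
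\[
\int\log|Q|\,d(\mu*\omega_\eta)\geq\int\log|Q|\,d\mu-\eps\deg Q .
\]
\end{lemma}

\begin{proof}
Tameness is clear. For the inequality it suffices to treat $Q(z)=z-x$ with $x\in\overline\Q_v$. Let $\eta\leq1/4$, and for $w\in\overline\Q_v$ put $F(w)=\int\log|w+u|\,d\omega_\eta(u)$.

By scaling, $F(w)\geq\log\eta-C_1$, where $C_1$ depends only on $K_v$. If $|w|\geq2\eta$, then $F(w)\geq\log|w|-2\eta/|w|$. Hence $F(w)\geq\log|w|-C_2$ for all $w$, and $F(w)\geq\log|w|-2\sqrt\eta$ for $|w|\geq\sqrt\eta$. Take $w=y-x$ and integrate with respect to $\mu$. The loss is at most
\[
2\sqrt\eta+C_2\,\mu(\{y:|y-x|<\sqrt\eta\}).
\]
This tends to $0$ uniformly in $x$, since $\mu$ has compact support and no atoms.
\end{proof}

\begin{lemma}\label{L:random}
Let $\mu$ be tame, and let $y_1,y_2,\dots$ be independent random points with law $\mu$.
\begin{enumerate}
\item[(a)] For $1\leq i<j\leq n+1$, put $f_{ij}(z)=\prod_{k\leq n+1,\ k\neq i,j}(z-y_k)$. Then
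\[
\E\,\max_{i<j}\log\|f_{ij}\|_v\leq o(n).
\]
\item[(b)] For large $n$ divisible by $d_v$, there are monic polynomials $T_{v,n}\in\Q_v[z]$ of degree $n$ with the following properties. Their zeros are simple, lie in $\supp\mu$, and are at least $n^{-3}$ apart. The uniform measures on the zeros tend weakly to $\mu$. Uniformly over the zeros $\xi$,
\[
\log|T_{v,n}'(\xi)|\geq-nU_\mu(\xi)-o(n).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $\eta\in(0,1)$. The kernel $k_\eta$ is uniformly continuous on $(\supp\mu)^2$. By the law of large numbers,
\[
\Delta_n=\max_{z\in\supp\mu}\Big|\frac1{n+1}\sum_{k\leq n+1}k_\eta(z,y_k)-\int k_\eta(z,y)\,d\mu(y)\Big|
\]
therefore tends to $0$ almost surely and boundedly. We have $\log|f_{ij}(z)|\leq\sum_{k\leq n+1}k_\eta(z,y_k)+2\log(1/\eta)$. So \eqref{E:trunc} gives
\[
\log\|f_{ij}\|_v\leq(n+1)(2C\eta+\Delta_n)+O_\eta(1).
\]
Since $\eta$ is arbitrary, (a) follows.

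(b) Let $T$ be the monic polynomial with zeros $\sigma y_k$, where $\sigma\in G_v$ and $k\leq n/d_v$. Almost surely its zeros become equidistributed with respect to $\mu$.

For $k\neq l$, the event $|y_k-\sigma y_l|<n^{-3}$ has probability $O(n^{-3})$. The same holds for $k=l$ and $\sigma\neq1$, because $1-\sigma$ is a nonzero $\Q_v$-linear map. So the separation holds with probability $1-O(1/n)$.

Given $y_k$, the variables $Z_l=\sum_\sigma\log|y_k-\sigma y_l|$, $l\neq k$, are independent. They have mean $-d_vU_\mu(y_k)$ and uniformly bounded fourth moments. Thus their sum differs from its mean by more than $n^{7/8}$ with probability $O(n^{-3/2})$. With probability $1-O(n^{-1/2})$ we therefore have, for all $k$,
\[
\log|T'(y_k)|\geq-(n-d_v)U_\mu(y_k)-n^{7/8}-3d_v\log n .
\]
By $G_v$-invariance the same bound holds at $\sigma y_k$. Hence suitable polynomials $T_{v,n}$ exist.
\end{proof}

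\begin{lemma}\label{L:roots}
Let $n\geq3$. Let $T\in K_v[z]$ be monic of degree $n$, with simple zeros $\xi_1,\dots,\xi_n\in K_v$ that are at least $n^{-3}$ apart. Suppose that $E\in K_v[z]_{<n}$ satisfies $|E(\xi_i)/T'(\xi_i)|\leq n^{-6}$ for all $i$. Then $T+E$ splits in $K_v$, with one zero within $n^{-4}$ of each $\xi_i$.
\end{lemma}

\begin{proof}
Put $c_j=E(\xi_j)/T'(\xi_j)$ and fix $i$. By Lagrange interpolation,
\[
(T+E)(z)=(z-\Phi(z))\prod_{j\neq i}(z-\xi_j),\qquad
\Phi(z)=\xi_i-c_i-\sum_{j\neq i}c_j\frac{z-\xi_i}{z-\xi_j}.
\]
On $D_i=\{z\in K_v:|z-\xi_i|\leq n^{-4}\}$ we have $|z-\xi_j|\geq|\xi_i-\xi_j|/2$ for $j\neq i$. Hence $|\Phi(z)-\xi_i|\leq3n^{-6}\leq n^{-4}$ on $D_i$, and $\Phi$ has Lipschitz constant at most $4n^{-2}<1$ there. So $\Phi$ has a fixed point in $D_i$. The $n$ sets $D_i$ are disjoint.
\end{proof}

\subsection{Mahler measure, resultants and lattices}
The Mahler measure of $R=a\prod_{i=1}^n(z-x_i)\in\Z[z]$ is $M(R)=|a|\prod\max(1,|x_i|)$. Thus $h(\alpha)=(\log M(P_\alpha))/\deg\alpha$. Mahler \cite{Mah} proved that
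\begin{equation}\label{E:Mahler}
|\Disc R|\leq n^nM(R)^{2n-2}.
\end{equation}

Every nonzero integer $a$ satisfies $\prod_{v\in V}|a|_v\geq1$. Apply this to the resultant of $P_\alpha$ and a nonzero $Q\in\Z[z]$ with $Q(\alpha)\neq0$. Since $|b_\alpha|_p\leq1$, we get
\begin{equation}\label{E:res}
\sum_{v\in V}\int\log|Q|_v\,d\mu_{\alpha,v}\geq-\deg Q\cdot\frac{\log b_\alpha}{\deg\alpha}.
\end{equation}

We need one result from the geometry of numbers. It follows from Banaszczyk's transference theorem \cite{Ban} for Euclidean norms, together with John's ellipsoid theorem.

\begin{result}\label{R:transfer}
Let $\Lambda$ be a lattice of full rank in a real normed space of dimension $n$. Suppose that every nonzero linear form taking integer values on $\Lambda$ has norm at least $\delta>0$. Then every point of the space lies within $n^2/\delta$ of $\Lambda$.
\end{result}

\section{Proof of Theorem~\ref{T:measures}}\label{S:measures}

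That (ii) implies (i) follows from \eqref{E:res} and the upper semicontinuity of $\log|Q|_v$. For the converse we begin with an algebraic lemma.

\begin{lemma}\label{L:hankel}
Let $\phi:\Z[z]_{<n}\to\Z$ be a nonzero linear form. There are integers $r\geq1$ and $m\geq0$ with $2r+m=n+1$, a nonzero integer $a$, and a nonzero $G\in\Z[z]$ of degree at most $r$, such that
\[
\det\Big(\phi\Big(z^{i+j}\prod_{k=1}^m(z-y_k)\Big)\Big)_{0\leq i,j<r}=a\prod_{k=1}^mG(y_k)
\]
as polynomials in $y_1,\dots,y_m$.
\end{lemma}

\begin{proof}
For $1\leq r\leq(n+1)/2$, let $D_r$ be the determinant on the left, with $m=n+1-2r$. It is a symmetric polynomial with integer coefficients, of degree at most $r$ in each variable. We have $D_1\neq0$ because $\phi\neq0$. Let $r$ be maximal with $D=D_r\neq0$. If $m\leq1$ there is nothing to prove, so let $m\geq2$.

Put $F=\prod_{k=3}^m(z-y_k)$ and $A=(\phi(z^{i+j}F))_{0\leq i,j\leq r}$. By maximality $\det A=0$. So the cofactor matrix $(A^*_{ij})$ has rank at most one over $\Q(y_3,\dots,y_m)$.

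Let $N(y)$ be the $r\times(r+1)$ matrix whose rows are the coefficient vectors of $z^i(z-y)$, $0\leq i<r$. Deleting its column of index $i$, where $0\leq i\leq r$, leaves the minor $(-y)^i$. By the Cauchy--Binet formula,
\[
D=\det\big(N(y_1)\,A\,N(y_2)^{\mathsf T}\big)=\sum_{i,j=0}^rA^*_{ij}\,y_1^iy_2^j .
\]
Hence $D$ is the product of a polynomial in $y_1$ and a polynomial in $y_2$, with coefficients in $\Q(y_3,\dots,y_m)$. So $\partial_1D/D$ does not depend on $y_2$. By symmetry there is one rational function $\psi$ with $\partial_kD/D=\psi(y_k)$ for all $k$.

Specializing $y_2,\dots,y_m$ to suitable integers shows that $\psi=G'/G$ for a nonzero $G\in\Z[z]$ of degree at most $r$, which we may take to be primitive. All partial derivatives of $D/\prod G(y_k)$ vanish, so this quotient is a nonzero rational number $a$. By Gauss's lemma, $a$ is an integer.
\end{proof}

In the next two propositions, $\mu$ is an adelic measure that satisfies \eqref{E:arith} with some $\lambda\geq0$, and every $\mu_v$ is tame. We put
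\[
s=\#V,\qquad I=\sum_{v\in V}I(\mu_v),\qquad\lambda'=\max(\lambda,I/2),
\]
and we let $\Z_S=\Z[1/p:p\in S]$. By the product formula, \eqref{E:arith} also holds for nonzero $Q\in\Z_S[z]$.

\begin{proposition}\label{P:dual}
Uniformly over all nonzero linear forms $\phi:\Z_S[z]_{<n}\to\Z_S$, we have
\[
\sum_{v\in V}\log\|\phi\|_v\geq-n\lambda'-o(n).
\]
\end{proposition}

\begin{proof}
Multiplying $\phi$ by a unit of $\Z_S$ does not change the left side. So we may assume that $\phi$ is integral. Let $r,m,a,G$ be as in Lemma~\ref{L:hankel}.

Fix $v$, and take $y_1,\dots,y_{n+1}$ and $f_{ij}$ as in Lemma~\ref{L:random}(a). Split the indices into $A=\{1,\dots,r\}$, $B=\{r+1,\dots,2r\}$, and the set $C$ of the remaining $m$ indices. For $i\in A$ and $j\in B$,
\[
f_{ij}=\prod_{k\in A\setminus\{i\}}(z-y_k)\prod_{k\in B\setminus\{j\}}(z-y_k)\prod_{k\in C}(z-y_k).
\]
The coefficient matrix of the $r$ polynomials $\prod_{k\in A\setminus\{i\}}(z-y_k)$ has determinant $\pm W_A$, where $W_A$ is the Vandermonde determinant of $(y_k)_{k\in A}$. One sees this by evaluating them at the points $y_k$, $k\in A$. The same holds for $B$. Therefore
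\[
\det\big(\phi(f_{ij})\big)_{i\in A,\,j\in B}=\pm a\,W_AW_B\prod_{k\in C}G(y_k).
\]

The left side has absolute value at most $\big(n\|\phi\|_v\max\|f_{ij}\|_v\big)^r$. Take logarithms, divide by $r$, and take expectations. Both $\E\log|W_A|_v$ and $\E\log|W_B|_v$ equal $-\binom r2I(\mu_v)$. So Lemma~\ref{L:random}(a) gives
\[
\frac1r\log|a|_v-(r-1)I(\mu_v)+\frac mr\int\log|G|_v\,d\mu_v\leq\log\|\phi\|_v+o(n),
\]
with an error term that does not depend on $\phi$. Now sum over $v$, and use $\sum_v\log|a|_v\geq0$ together with \eqref{E:arith} for $G$. This yields
\[
\sum_{v\in V}\log\|\phi\|_v\geq-(r-1)I-m\lambda-o(n)\geq-(2r-2+m)\lambda'-o(n).
\]
Since $2r-2+m=n-1$, the proof is complete.
\end{proof}

\begin{proposition}\label{P:approx}
Let $\eps>0$ and let $n$ be sufficiently large. For any polynomials $g_v\in\Q_v[z]_{<n}$, $v\in V$, there is $f\in\Z_S[z]_{<n}$ with
\[
\|f-g_p\|_p\leq e^{-\eps n}\quad(p\in S),\qquad\|f-g_\infty\|_\infty\leq e^{(\lambda+s\eps)n}.
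\]
\end{proposition}

\begin{proof}
We first prove this with $\lambda'$ in place of $\lambda$. Put
\[
\Lambda_p=\{f\in\Q_p[z]_{<n}:\|f\|_p\leq e^{-\eps n}\},
\]
and let $\Lambda$ be the set of $f\in\Z_S[z]_{<n}$ that lie in $\Lambda_p$ for all $p\in S$. Each $\Lambda_p$ is a compact open $\Z_p$-module. So $\Lambda$ is a lattice of full rank in $\R[z]_{<n}$, with $\Lambda\otimes\Z_p=\Lambda_p$ and $\Lambda\otimes\Z_S=\Z_S[z]_{<n}$.

Let $\phi$ be a nonzero linear form with $\phi(\Lambda)\subset\Z$. Then $\phi$ maps $\Z_S[z]_{<n}$ into $\Z_S$ and $\Lambda_p$ into $\Z_p$. The latter gives $\|\phi\|_p=O(e^{\eps n})$. By Proposition~\ref{P:dual},
\[
\log\|\phi\|_\infty\geq-(\lambda'+(s-1)\eps)n-o(n).
\]
By Result~\ref{R:transfer}, for large $n$ every point of $\R[z]_{<n}$ lies within $\rho=e^{(\lambda'+s\eps)n}$ of $\Lambda$. Since $\Z_S$ is dense in $\prod_{p\in S}\Q_p$, some $f_0\in\Z_S[z]_{<n}$ satisfies the conditions at the primes of $S$. Adding to $f_0$ a point of $\Lambda$ within $\rho$ of $g_\infty-f_0$ gives the required $f$.

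It remains to show that $\lambda'=\lambda$. Apply what we have proved with $g_p=0$ and $\|g_\infty\|_\infty=2\rho$. We obtain $f\neq0$ with
\[
\sum_{v\in V}\log\|f\|_v\leq(\lambda'+\eps)n+\log3 .
\]
By \eqref{E:arith} and \eqref{E:intnorm}, $-\lambda n\leq(\lambda'+\eps)n+\log3-nI$. As $n$ is large and $\eps$ is arbitrary, $I\leq\lambda+\lambda'$. If $\lambda'=I/2$, this says that $I/2\leq\lambda$. So $\lambda'=\lambda$ in all cases.
\end{proof}

\begin{proof}[Proof that {\rm(i)} implies {\rm(ii)}]
\emph{Step 1: smoothing.} We claim that no $\mu_v$ has an atom. Suppose that $\mu_v(\{y\})=\kappa>0$, and fix $N$ with $\kappa(N/d_v-1)>1$. Consider the values at $y$ of the polynomials of degree less than $N$ with coefficients in $\{0,\dots,H\}$. By the pigeonhole principle there is a nonzero $Q\in\Z[z]_{<N}$, with coefficients at most $H$ in absolute value, such that $|Q(y)|_v=O(H^{1-N/d_v})$. For this $Q$ the left side of \eqref{E:arith} is at most
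\[
\big(1-\kappa(N/d_v-1)\big)\log H+O(1).
\]
This contradicts \eqref{E:arith} for large $H$, and the claim follows.

Fix $\eps>0$. By Lemma~\ref{L:smooth} there is an adelic measure $\tilde\mu$, with tame components, that satisfies \eqref{E:arith} with $\tilde\lambda=\lambda+\eps$. We may take each $\tilde\mu_v$ as close to $\mu_v$ as we wish in the weak topology, and supported within $\eps$ of $\supp\mu_v$. From now on, the norms and the polynomials $T_{v,n}$ are those attached to $\tilde\mu$.

\emph{Step 2: rounding.} Fix distinct primes $l_1,l_2\notin S$, and put $l=l_1^2l_2$. Choose an integer $a_0$ with $a_0\equiv l_1\pmod{l_1^2}$ and $a_0\equiv1\pmod{l_2}$. Let $n$ be a large multiple of $d$, and let $b$ be the least power of $l_2$ with $b\geq l\,e^{(\tilde\lambda+(s+1)\eps)n}$. Put $P_0=bz^n+a_0$. Apply Proposition~\ref{P:approx} to
\[
g_v=(bT_{v,n}-P_0)/l,
\]
and let $P=P_0+lf$. Then $P/b=T_{v,n}+E_v$, where $\deg E_v<n$ and $\|E_v\|_v\leq e^{-\eps n}$ for every $v\in V$.

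By Lemma~\ref{L:random}(b), at each zero $\xi$ of $T_{v,n}$ we have
\[
|E_v(\xi)/T_{v,n}'(\xi)|_v\leq e^{-\eps n+o(n)}\leq n^{-6}.
\]
By Lemma~\ref{L:roots}, $P$ splits in $K_v$, with one zero within $n^{-4}$ of each zero of $T_{v,n}$.

In particular, the zeros of $P$ in $K_p$ are integral for $p\in S$. So $P\in\Z[z]$, and then $P\equiv P_0\pmod l$. Hence $P$ is Eisenstein at $l_1$. It is also primitive, since $b$ is a power of $l_2$ and $P(0)$ is prime to $l_2$. Thus $P=P_\alpha$ for some $\alpha$ of degree $n$ with $b_\alpha=b$.

As $n\to\infty$ through the multiples of $d$, we have $\mu_{\alpha,v}\to\tilde\mu_v$ and $(\log b)/n\to\lambda+(s+2)\eps$. Letting $\eps$ tend to $0$ sufficiently slowly with $n$ gives (ii), with the stated degrees.
\end{proof}

\section{Proof of Theorem~\ref{T:leading}}\label{S:leading}

\begin{lemma}\label{L:minimax}
Let $\Sigma$ be an adelic set with $t(\Sigma)>0$. There is an adelic measure supported on $\Sigma$ that satisfies \eqref{E:arith} with $\lambda=\log(1/t(\Sigma))$.
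\end{lemma}

\begin{proof}
Let $\mathcal M$ be the compact convex set of families $(\mu_v)$ of probability measures on the sets $\Sigma_v$. For nonzero $Q\in\Z[z]$ and $\delta>0$, the function
\[
\Psi_{Q,\delta}(\mu)=\lambda\deg Q+\sum_{v\in V}\int\log\max(|Q|_v,\delta)\,d\mu_v
\]
is continuous and affine on $\mathcal M$. We claim that any finitely many of these functions, say $\Psi_{Q_i,\delta_i}$ for $i\leq k$, are simultaneously nonnegative at some point of $\mathcal M$.

If not, their joint image is a compact convex subset of $\R^k$ that misses the closed positive orthant. By separation, there are real numbers $a_i\geq0$ with $\sum a_i\Psi_{Q_i,\delta_i}<0$ on $\mathcal M$. By compactness we may take the $a_i$ to be rational, and then integral. Put $Q=\prod Q_i^{a_i}$. Evaluating at point masses placed where the functions $|Q|_v$ are largest gives
\[
\log\|Q\|_\Sigma+\lambda\deg Q<0 .
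\]
This contradicts \eqref{E:t} if $\deg Q\geq1$, and it contradicts $\prod_{v\in V}|Q|_v\geq1$ if $Q$ is constant. The claim follows.

By compactness, some $\mu\in\mathcal M$ makes all the $\Psi_{Q,\delta}$ nonnegative. Letting $\delta\to0$ gives \eqref{E:arith}. Averaging each $\mu_v$ over $G_v$ does not change the integrals in \eqref{E:arith}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:leading}]
Let $\{\alpha_n\}$ approach $\Sigma$, and let $Q\in\Z[z]$ be nonzero of degree at most $N$. Then $Q(\alpha_n)\neq0$ for large $n$. So \eqref{E:res} gives
\[
\liminf_{n\to\infty}\frac{\log b_{\alpha_n}}{\deg\alpha_n}\geq-\frac1N\log\|Q\|_\Sigma .
\]
This proves the first assertion. For the second, apply Theorem~\ref{T:measures} to the measure of Lemma~\ref{L:minimax}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:interval}]
Take $S=\emptyset$ and $K_\infty=\R$, so that $d=1$. Theorem~\ref{T:leading} gives $\liminf b_n(J)^{1/n}\geq1/t(J)$. Let $J'$ be a compact interval of positive length in the interior of $J$. Applied to $J'$, the theorem gives
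\[
\limsup_{n\to\infty}b_n(J)^{1/n}\leq1/t(J').
\]
Let $g$ be the maximum over $J$ of the Green function of $J'$ with pole at infinity. The Bernstein--Walsh inequality $\|Q\|_J\leq e^{g\deg Q}\|Q\|_{J'}$ gives $t(J)\leq e^gt(J')$. Finally, $g\to0$ as $J'$ increases to $J$.
\end{proof}

\begin{remark}
Pritsker \cite{Pri} proved that $t([0,1])>0.4213$. So $\lim b_n([0,1])^{1/n}<2.3737$. The classical polynomials of Gorshkov and Wirsing (see \cite[Chapter~10]{Mon}) give $2.3768\ldots$.
\end{remark}

\section{Proof of Theorem~\ref{T:padic}}\label{S:padic}

The lower bound is part of Result~\ref{R:BZ}. For the upper bound we take $K_\infty=\R$ and the adelic set $\Sigma$ with $\Sigma_\infty=[-2,2]$ and $\Sigma_p=O_p$. The main task is to bound $t(\Sigma)$ from below. We put
\[
w_p=\frac{\log p}{e_p},\qquad\gamma_p=\frac{w_p}{q_p-1},
\]
so that $\Gamma=\sum_{p\in S}\gamma_p$.

\begin{lemma}\label{L:local}
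Let $p\in S$ and $0<\delta\leq1/2$. Let $\omega$ be normalized Haar measure on a union of $\nu\geq(1-\delta)q_p$ residue classes of $O_p$. Let $R\in\Z[z]$ be primitive and squarefree, of degree $n\geq1$, and put $J_p(R)=-\int\log|R|_p\,d\omega$. Then
\begin{align}
J_p(R)&\leq(1+2\delta)\,n\gamma_p,\label{E:trivial}\\
J_p(R)&\leq\frac12(1+2\delta)\,n\gamma_p-\frac{\log|\Disc R|_p}{2n}+\log p+\frac{2n\log p}{p(p-1)}.\label{E:disc}
\end{align}
\end{lemma}

\begin{proof}
Write $q=q_p$, $w=w_p$ and $|\cdot|=|\cdot|_p$. Let $x_1,\dots,x_n$ be the zeros of $R$ in $\overline\Q_p$. Since $R$ is primitive, $|R(x)|=\prod_{|x_i|\leq1}|x-x_i|$ for $x\in O_p$, and
\[
|\Disc R|=\prod_{i\neq j}\frac{|x_i-x_j|}{\max(1,|x_i|)\max(1,|x_j|)},
\]
where every factor is at most $1$.

For $u>0$, partition the closed unit disc of $\overline\Q_p$ into open discs $B$ of radius $e^{-u}$. Let $m_B$ be the number of zeros of $R$ in $B$. Then
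\[
J_p(R)=\int_0^\infty\sum_B\omega(B)m_B\,du,\qquad
\int_0^\infty\sum_B\binom{m_B}2\,du\leq-\frac12\log|\Disc R| .
\]
If $(k-1)w<u<kw$, then each $\omega(B)$ is $0$ or $\nu^{-1}q^{1-k}$. Summing over $k\geq1$ gives
\[
J_p(R)\leq\frac{nwq}{\nu(q-1)}\leq\frac{n\gamma_p}{1-\delta}\leq(1+2\delta)\,n\gamma_p,
\]
which is \eqref{E:trivial}. In the same way, the range $u>w$ contributes at most
\[
\frac{nw}{\nu(q-1)}\leq\frac{2n\log p}{p(p-1)} .
\]

For the range $0<u<w$ we use the inequality
\[
ym\leq\binom m2+\frac{y^2}2+y\qquad(y\geq0,\ m\in\Z_{\geq0}).
\]
It is clear for $m=0$. For $m\geq1$, the right side exceeds the left by $\frac12(m-y-1)^2+\frac12(m-1)$. Take $y=n\omega(B)$ and $m=m_B$, sum over $B$, and divide by $n$. Since $\sum\omega(B)^2=1/\nu$, we get
\[
\sum_B\omega(B)m_B\leq\frac1n\sum_B\binom{m_B}2+\frac n{2\nu}+1 .
\]
Integrate over $0<u<w$, and use $w/\nu\leq(1+2\delta)\gamma_p$ and $w\leq\log p$. This gives \eqref{E:disc}.
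\end{proof}

\begin{proposition}\label{P:cheb}
Every primitive $Q\in\Z[z]$ satisfies
\[
\sum_{p\in S}\log\max_{O_p}|Q|_p\geq-\log M(Q)-\Big(\frac\Gamma2+11\Big)\deg Q .
\]
Consequently $\log(1/t(\Sigma))\leq\Gamma/2+11+\log2$.
\end{proposition}

\begin{proof}
For $j\geq1$, let $R_j$ be the product of the distinct primitive irreducible factors of $Q$ that have multiplicity at least $j$. Then $Q=\pm\prod_jR_j$, each $R_j$ is primitive and squarefree, $R_{j+1}$ divides $R_j$, and $R_j=1$ for large $j$.

For $p\in S$, put
\[
\tau_p=\sum_{p'\in S,\ p'\geq p}\gamma_{p'},\qquad\delta_p=\frac1{2(1+\tau_p)^2}.
\]
The intervals $(\tau_p-\gamma_p,\tau_p)$ are disjoint, so
\begin{equation}\label{E:deltasum}
\sum_{p\in S}2\delta_p\gamma_p\leq\int_0^\infty\frac{d\tau}{(1+\tau)^2}=1 .
\end{equation}

Let $j(p)$ be the least $j$ with $\deg R_j\leq\delta_pp$. Remove from $O_p$ the residue classes on which the reduction of $R_{j(p)}$ vanishes. At most $\delta_pq_p$ classes are removed. Let $\omega_p$ be normalized Haar measure on the remaining ones, and define $J_p$ with this measure. Since the layers divide one another,
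\begin{equation}\label{E:avoid}
J_p(R_j)=0\quad\text{whenever}\quad\deg R_j\leq\delta_pp .
\end{equation}

Fix a layer $R=R_j$ of degree $n\geq1$. We use \eqref{E:disc} for $p\leq n$, we use \eqref{E:trivial} for $n<p<n/\delta_p$, and we use \eqref{E:avoid} for the remaining primes of $S$. By \eqref{E:Mahler},
\[
-\frac1{2n}\sum_{p\in S}\log|\Disc R|_p\leq\frac{\log|\Disc R|}{2n}\leq\log M(R)+\frac{\log n}2 .
\]
We also have $\frac12\log n\leq0.19n$, Chebyshev's bound $\sum_{p\leq n}\log p\leq n\log4$, and $\sum_p\frac{\log p}{p(p-1)}<0.76$. Together with \eqref{E:deltasum}, these give
\begin{equation}\label{E:layer}
\sum_{p\in S}J_p(R)\leq\log M(R)+n\Big(\frac12\sum_{\substack{p\in S\\p\leq n}}\gamma_p+\sum_{\substack{p\in S\\n<p<n/\delta_p}}\gamma_p+4.1\Big).
\end{equation}

It remains to bound the middle range of primes. Let $\tau=\sum_{p\in S,\ p>n}\gamma_p$. For $p>n$ we have $\tau_p\leq\tau$, so the primes in this range satisfy $n<p<2(1+\tau)^2n$. Recall Mertens' estimate
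\[
\Big|\sum_{p\leq x}\frac{\log p}p-\log x\Big|\leq2\qquad(x\geq1).
\]
Since $\gamma_p\leq\frac{\log p}p+\frac{\log p}{p(p-1)}$, the second sum in \eqref{E:layer} is at most
\[
\log2+2\log(1+\tau)+4.76\leq\frac\tau2+6.8 .
\]
Here we used $2\log(1+\tau)-\tau/2\leq2\log4-3/2$. Hence
\[
\sum_{p\in S}J_p(R)\leq\log M(R)+n\Big(\frac\Gamma2+11\Big).
\]
Sum this over the layers, and use $\log\max_{O_p}|Q|_p\geq\int\log|Q|_p\,d\omega_p$. This proves the first assertion.

For the second, let $N=\deg Q$. The polynomial $\zeta^NQ(\zeta+1/\zeta)$ has the same leading coefficient as $Q$. Each zero $x$ of $Q$ has the form $\zeta+1/\zeta$ with $|\zeta|\geq1$, and then $\max(1,|x|)\leq2|\zeta|$. Jensen's formula on the unit circle now gives
\[
\max_{[-2,2]}|Q|\geq2^{-N}M(Q).
\]
Thus $\log\|Q\|_\Sigma\geq-N(\Gamma/2+11+\log2)$ for primitive $Q$. Multiplying $Q$ by a nonzero integer does not decrease $\|Q\|_\Sigma$.
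\end{proof}

Put $\lambda=\log(1/t(\Sigma))$. By Proposition~\ref{P:cheb} and \eqref{E:betaGamma},
\begin{equation}\label{E:final}
\lambda+\log2\leq\beta+0.57+11+2\log2<\beta+13 .
\end{equation}
Theorem~\ref{T:leading} gives totally real numbers $\alpha_n\in L_S$, of degrees tending to infinity, with $\limsup h(\alpha_n)\leq\lambda+\log2$. This proves the upper bound in Theorem~\ref{T:padic}. To obtain algebraic integers, we trade the leading coefficient for one large conjugate, as in the usual construction of Pisot numbers.

\begin{proof}[End of the proof of Theorem~\ref{T:padic}]
Let $\mu$ be the measure of Lemma~\ref{L:minimax}, and fix $\eps>0$. We follow Steps 1 and 2 of Section~\ref{S:measures} with two changes. We take $b=1$, and we replace $T_{\infty,n}$ in the definition of $g_\infty$ by $(z-B)T$, where
\[
T=T_{\infty,n-1},\qquad B=e^{(\tilde\lambda+(s+1)\eps)n}.
\]
Nothing changes at the finite places. So we obtain a monic irreducible $P\in\Z[z]$ of degree $n$ that splits in every $K_p$. At infinity, $P=(z-B)T+E$ with $\deg E<n$ and $\|E\|_\infty\leq lBe^{-\eps n}$.

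Let $a$ be the coefficient of $z^{n-1}$ in $E$. It is the sum of $E(\xi)/T_{\infty,n}'(\xi)$ over the zeros of $T_{\infty,n}$, so $|a|\leq Be^{-\eps n+o(n)}$. Put
\[
B_1=B-a,\qquad T_1=(z-B_1)T,\qquad E_1=E-aT .
\]
Then $P=T_1+E_1$ and $\deg E_1<n-1$. At a zero $\xi$ of $T$,
\[
\frac{E_1(\xi)}{T_1'(\xi)}=\frac{E(\xi)}{(\xi-B_1)T'(\xi)},
\]
which has absolute value at most $e^{-\eps n+o(n)}$. By Lagrange interpolation, $E_1(B_1)/T_1'(B_1)$ is minus the sum of these $n-1$ numbers. So Lemma~\ref{L:roots} applies to $T_1$ and $E_1$.

Thus, for large $n$, all zeros of $P$ are real. One of them has absolute value at most $2B$, and the others have absolute value at most $2+2\eps$. A zero $\alpha$ of $P$ is therefore a totally real algebraic integer in $L_S$, of degree $n$, with
\[
h(\alpha)\leq\lambda+(s+2)\eps+\log(2+2\eps)+\frac{\log2}n .
\]
By \eqref{E:final}, this is less than $\beta+13$ when $\eps$ is small and $n$ is large.
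\end{proof}

\section{Further discussion}\label{S:further}

Theorem~\ref{T:leading} shows that Result~\ref{R:LL} is sharp for a given set exactly when $t(\Sigma)=c(\Sigma)^{1/2}$. This does happen. Let $\Sigma$ be the disc $|z-\frac12|\leq\frac14$, and write $Q=(2z-1)^kQ_1$ with $Q_1(\frac12)\neq0$. Then $\|Q\|_\Sigma\geq2^{-k}|Q_1(\frac12)|\geq2^{-\deg Q}$, so $t(\Sigma)=\frac12=c(\Sigma)^{1/2}$.

The results above leave the following questions open.
\begin{enumerate}
\item Corollary~\ref{C:interval} shows that two constants are equal, but it does not evaluate them. What is $t([0,1])$?
\item We have not optimized the constant $13$, but some correction to $\beta$ is needed. For $S=\{p\}$ with $p$ odd and $K_p=\Q_p$, Pottmeyer \cite{Pot} proved the lower bound $\log(p/2)/(p+1)$, which is asymptotic to $2\beta$ as $p\to\infty$. If $S$ consists of the primes up to $X$ and $K_p=\Q_p$, does $\liminf_{\alpha\in L_S}h(\alpha)-\frac12\log X$ converge as $X\to\infty$?
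\item Does Theorem~\ref{T:padic} have an analogue for Zariski dense sets of totally $p$-adic points on a variety of higher dimension? Lemma~\ref{L:hankel} is special to the projective line.
\end{enumerate}

\end{document}
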